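\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Rational approximation and complete intersections]{On Rational Approximation of Holomorphic Maps to Complete Intersections of Low Degree}
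\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Holomorphic discs in a rationally connected projective manifold can be approximated by rational curves. We prove an analogue in any number of variables, in a range of Tsen--Lang type. If $X$ is a smooth complete intersection of $R$ forms of degree $d$ in at least $5R(3d)^n$ variables, then every holomorphic map from a closed $n$-dimensional polydisc to $X$ is a uniform limit of morphisms $\bP^n\to X$. We also prove a real version. The main tool is a Runge theorem for holomorphic families of very free rational curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Runge's theorem approximates holomorphic functions by rational ones. For maps to a projective variety, the approximating functions must also satisfy the equations of the variety exactly, so the problem becomes a Diophantine one over $\bC(z_1,\ldots,z_n)$. By the theorem of Tsen and Lang, a form of degree $d$ over this field has a nontrivial zero as soon as it has more than $d^n$ variables. This paper shows that, for nonsingular forms with constant coefficients, a bound of the same order is enough for approximation.

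\subsection{Rational approximation in $n$ variables}

Varieties are defined over $\bC$. A map on a compact set is called holomorphic if it is defined and holomorphic on a neighbourhood of that set.

\begin{defi}
A \emph{box} in $\bC^n$ is a product of $n$ nonempty compact convex subsets of $\bC$. A smooth projective variety $X$ has \emph{property $(\mathrm{R}_n)$} if every holomorphic map from a box $K\subset\bC^n$ to $X$ is a uniform limit of rational maps $\bC^n\dashrightarrow X$ which are regular on $K$.
\end{defi}

The case of one variable is understood.

\begin{thm}[\cite{DGX}]
Every smooth projective rationally connected variety has property $(\mathrm{R}_1)$.
\end{thm}

In several variables, the known sufficient condition is algebraic ellipticity in the sense of Gromov.

\begin{thm}[\cite{Gro}, \cite{For1}]\label{Elliptic}
Every smooth projective algebraically elliptic variety has property $(\mathrm{R}_n)$ for all $n$.
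\end{thm}

This covers quadrics and, by \cite{KZ}, smooth cubic hypersurfaces of dimension at least two. However, algebraically elliptic varieties are unirational. The known bounds for unirationality of all smooth hypersurfaces of degree $d$ require a number of variables which is at least doubly exponential in $d$; see \cite{BR}. For fixed $n$, the Tsen--Lang theorem suggests that far fewer variables should suffice.

\begin{question}\label{Q}
Is there a constant $C_n$ such that every smooth hypersurface of degree $d$ in at least $C_nd^n$ variables has property $(\mathrm{R}_n)$?
\end{question}

To our knowledge, no bound polynomial in $d$ was available for any $n\geq2$. We answer Question \ref{Q} affirmatively, and the approximating maps can be taken without points of indeterminacy. In what follows, a set or a map is called \emph{real} if it is compatible with complex conjugation.

\begin{thm}\label{MainThm}
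Let $n\geq1$ and $d\geq2$. Let $X\subset\bP^{N-1}$ be a smooth complete intersection of $R$ forms of degree $d$, where
\begin{equation}\label{Range}
N\geq 5R(3d)^n.
\end{equation}
Let $K\subset\bC^n$ be a box and $\varphi:K\to X$ be a holomorphic map.
\begin{enumerate}
\item The map $\varphi$ is a uniform limit on $K$ of morphisms $\bP^n\to X$.
\item If the forms, $K$ and $\varphi$ are real, then $\varphi$ is a uniform limit on $K$ of morphisms $(\bP^1)^n\to X$ defined over $\bR$.
\end{enumerate}
\end{thm}

\begin{cor}\label{MainCor}
Let $X$ be as in Theorem \ref{MainThm}.
\begin{enumerate}
\item Let $V\subset\bC^n$ be a smooth closed subvariety and $K\subset V$ be a polynomially convex compact set. Every null-homotopic holomorphic map from a neighbourhood of $K$ in $V$ to $X$ is a uniform limit on $K$ of morphisms $\bP^n\to X$.
\item Assume that the forms are real. Let $V\subset\bR^n$ be a compact nonsingular real algebraic set. Every null-homotopic $C^\infty$ map $V\to X(\bR)$ is a limit of regular maps in the $C^\infty$ topology.
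\end{enumerate}
\end{cor}

\begin{rmk}
We do not claim that (\ref{Range}) is optimal, and we do not treat targets whose equations vary with the point of $K$. Property $(\mathrm{R}_n)$ for $n=\dim X$ implies unirationality, but this value of $n$ is outside the range (\ref{Range}).
\end{rmk}

\subsection{Families of very free curves}

Approximation by entire maps, rather than rational ones, was settled recently.

\begin{thm}[\cite{ADGWX}]\label{Oka}
Every smooth projective rationally connected variety is an Oka manifold.
\end{thm}

An entire map need not depend rationally on any of its variables, so we need a different statement.

\begin{defi}
Let $Y$ be a smooth quasi-projective variety of positive dimension. A morphism $\gamma:\bP^1\to Y$ is \emph{very free} if $\gamma^*T_Y$ is ample. A \emph{very free family} over a compact set $K\subset\bC^m$ is a holomorphic map $G:K\times\bP^1\to Y$ such that every $G(z,\cdot)$ is very free. A holomorphic map $\varphi:K\to Y$ is \emph{liftable} if $\varphi=G(\cdot,0)$ near $K$ for some very free family $G$.
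\end{defi}

\begin{thm}\label{MainThm2}
Suppose that every point of $Y$ lies on a very free curve. Let $K\subset\bC^m$ and $L\subset\bC$ be boxes. Then every holomorphic map $\varphi:K\times L\to Y$ is liftable, and is a uniform limit on $K\times L$ of very free families over $K$. If $Y$, $K$, $L$ and $\varphi$ are real, then the approximating families can be taken real.
\end{thm}

Theorem \ref{MainThm2} replaces a map in $n$ variables to $X$ by a map in $n-1$ variables to a space of rational curves on $X$. We show that, under (\ref{Range}), the smooth locus of this space again satisfies the hypothesis of Theorem \ref{MainThm2}. Repeating the process $n$ times gives Theorem \ref{MainThm}. Theorem \ref{Oka} is used only for Corollary \ref{MainCor}(1).

\subsection{Related works}

Runge approximation on compact Riemann surfaces by grafting rational curves goes back to Gournay \cite{Gou}. Approximation of sections over real and complex curves is studied in \cite{BW}, \cite{DGX} and \cite{Wu}. For sources of higher dimension, see \cite{BK} for homogeneous real targets and \cite{KM} for algebraically elliptic targets.

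We take the device of cutting the source into cells with small image from Alarc\'on and Forstneri\v{c} \cite{AF}. The passage from a pointwise hypothesis to approximation in several variables was achieved for entire maps in \cite{ADGWX}, and we claim no priority for any idea which Section 3 shares with that work.

The use of rational connectedness of spaces of curves in the Tsen--Lang range is due to de Jong and Starr \cite{dJS}. Spaces of maps to hypersurfaces have been studied by counting points over finite fields in \cite{BV} and \cite{BY}; see also \cite{Has}. Glas and Hase-Liu \cite{GH} combined such counts with jet schemes to control singularities, and Section 4 follows this strategy. There we also bound the dimension of the set of very singular combinations of the equations, in the spirit of \cite{RM}. To do so we use the sorting degeneration of \cite[Chapter 14]{Stu} and \cite{LP}.

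\section{Preliminaries}

\subsection{Very free curves}

In Sections 2 and 3, $Y$ is a smooth irreducible quasi-projective variety of dimension $s\geq1$. We refer to \cite[II.3 and IV.3]{Kol} for the following facts.

The very free curves form a smooth open subscheme $\cM\subset\Hom(\bP^1,Y)$, and the map
$$\cM\to Y\times Y,\qquad\gamma\mapsto(\gamma(0),\gamma(\infty))$$
is a submersion. Hence the union $Y^\circ$ of all very free curves is Zariski open in $Y$. A very free family over $K$ is the same thing as a holomorphic map $K\to\cM$.

Fix two distinct points $w_1,w_2\in\bP^1$. By splitting $\gamma^*T_Y$ into line bundles, we see that $\gamma$ is very free if and only if
\begin{equation}\label{TwoPoint}
H^0(\bP^1,\gamma^*T_Y)\to T_{\gamma(w_1)}Y\oplus T_{\gamma(w_2)}Y
\end{equation}
is surjective.

\subsection{Holomorphic maps on convex sets}

The next lemma is standard.

\begin{lem}\label{Stein}
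Let $K\subset\bC^m$ be a compact convex set.
\begin{enumerate}
\item Let $\varphi:K\to Y$ be holomorphic. There is a holomorphic map $\chi(z,a)$ to $Y$, defined near $K\times\{0\}\subset\bC^m\times\bC^s$, such that $\chi(z,0)=\varphi(z)$ and $\partial\chi/\partial a$ is invertible. If $Y$, $K$ and $\varphi$ are real, then $\chi$ can be taken real.
\item Let $\pi:Z\to Z'$ be a holomorphic submersion and $g:K\to Z$ be holomorphic. Let $\psi(z,v)$ be a holomorphic map to $Z'$, defined near $K\times\{0\}\subset\bC^m\times\bC^k$, with $\psi(z,0)=\pi(g(z))$. Then near $K\times\{0\}$ there is a holomorphic map $\tilde\psi$ to $Z$ with $\pi\circ\tilde\psi=\psi$ and $\tilde\psi(z,0)=g(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Work over a convex open neighbourhood of $K$. The bundle $\varphi^*T_Y$ has a holomorphic connection. Parallel transport along the segments issuing from one point gives a holomorphic frame. The graph of $\varphi$ has a Stein neighbourhood in $\bC^m\times Y$ by \cite{Siu}. By Cartan's Theorem B, the frame extends to holomorphic vector fields on this neighbourhood which are tangent to the factor $Y$. We obtain $\chi$ by composing their flows for times $a_1,\ldots,a_s$.

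In the real case, we start from a real frame at a real point of $K$. We intersect the Stein neighbourhood with its conjugate, and average the connection and the vector fields with their conjugates.

(2) The pullback of $Z$ by $\psi$ is a submersion over an open subset of $\bC^m\times\bC^k$, and $g$ is a section of it over $\{v=0\}$. On a Stein neighbourhood of this section, the vector fields $\partial/\partial v_i$ lift holomorphically. Apply to $g(z)$ the flows of the lifts for times $v_1,\ldots,v_k$.
\end{proof}

\section{Approximation in one variable with parameters}

\subsection{The gluing construction}

\begin{prop}\label{Gluing}
Let $K\subset\bC^m$, $M\subset\bC^k$ and $L\subset\bC$ be nonempty compact convex sets, and $\Phi:K\times M\to Y$ be holomorphic. Let $h:\bP^1\to M$ be a continuous map which is holomorphic near $L$. Assume that $\Phi(\cdot,h(w)):K\to Y$ is liftable for every $w\in\bP^1\setminus L$. Then
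$$\varphi:K\times L\to Y,\qquad\varphi(z,w):=\Phi(z,h(w))$$
is liftable, and is a uniform limit of very free families over $K$. If $Y,K,M,L,\Phi$ and $h$ are real, then the approximating families can be taken real.
\end{prop}

In the real case, the lifts in the hypothesis are not required to be real.

\begin{proof}
\textbf{Step 1: Local families of curves.}
Choose a compact convex polygon $L'$ which contains $L$ in its interior and near which $h$ is holomorphic. We may assume that the last coordinate of $h$ satisfies $h_k(w)=w$ near $L'$. Indeed, we can add such a coordinate to $h$, multiply $M$ by a large disc, and let $\Phi$ be independent of the new variable.

Apply Lemma \ref{Stein}(1) to $\Phi$, and call the result $\chi(z,\xi,a)$. Introduce parameters $u=(u_0,u_1)\in\bC^s\times\bC^s$, write $p=(z,u)$, and set
$$\Psi(p,\xi,a):=\chi(z,\xi,a+u_0+\xi_ku_1).$$

Let $\Sigma$ be the compact set $h(\bP^1\setminus\operatorname{int}L')$, and take $\xi^0\in\Sigma$. Precompose a lift of $\Phi(\cdot,\xi^0)$ with $t\mapsto t/(1+t^2)$. This gives a very free family over $K$ whose values at $t=0$ and at $t=\infty$ are both $\Phi(\cdot,\xi^0)$. Lemma \ref{Stein}(2), applied to $\cM\to Y\times Y$, extends it to a holomorphic family of rational curves $\Gamma(p,\xi,a,b;t)$ such that
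$$\Gamma(p,\xi,a,b;0)=\Psi(p,\xi,a),\qquad\Gamma(p,\xi,a,b;\infty)=\Psi(p,\xi^0,b).$$
Here $p$ is near $K\times\{0\}$, $\xi$ is near $\xi^0$, and $a,b\in\bC^s$ are small. The map $\Psi$ is locally biholomorphic in its last argument. Hence for small $t$ we can write
\begin{equation}\label{Ends}
\begin{aligned}
\Gamma(p,\xi,a,b;t)&=\Psi\bigl(p,\xi,a+tA(p,\xi,a,b,t)\bigr),\\
\Gamma(p,\xi,a,b;1/t)&=\Psi\bigl(p,\xi^0,b+tB(p,\xi,a,b,t)\bigr)
\end{aligned}
\end{equation}
with holomorphic maps $A$ and $B$. After shrinking the domains, $A$, $B$ and their first derivatives are bounded.

By compactness, finitely many points $\xi^0$ suffice for $\Sigma$. We can therefore fix an open neighbourhood $\Omega$ of $K\times\{0\}$ and numbers $\varepsilon,\delta>0$ with the following properties.
\begin{itemize}
\item The map $\Psi$ is defined and uniformly continuous for $p\in\Omega$, $\operatorname{dist}(\xi,M)<\delta$ and $|a|<\varepsilon$.
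\item For every ball of radius $\delta$ centred on $\Sigma$, one of the families $\Gamma$ is defined for $p\in\Omega$, $\xi$ in that ball and $|a|,|b|<\varepsilon$, and satisfies (\ref{Ends}) for $|t|<\varepsilon$.
\end{itemize}
These choices do not depend on the accuracy of the approximation.

\textbf{Step 2: A covering of $\bP^1$.}
Cut $\bP^1\setminus L'$ along a finite graph into Jordan domains $D_j$, so small that each $h(\overline{D_j})$ has diameter less than $\delta/2$. Let $E$ be the union of $L'$ and the graph. The complement of $E$ has finitely many components. By Mergelyan's theorem, for any $\eta\in(0,\delta/2)$ there is a rational map $h'$ to $\bC^k$, without poles on $E$, such that $|h'-h|<\eta$ on $E$.

Let $\zeta_j$ be a biholomorphism from $D_j$ to the unit disc. Choose $r_0\in(0,1)$ such that $|h'-h|<\eta$ holds outside the discs $\{|\zeta_j|\leq r_0\}$, and fix
$$r_0<r_1<r<r_2<r_3<1.$$
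We cover $\bP^1$ by the open sets
$$O:=\bP^1\setminus\bigcup_j\{|\zeta_j|\leq r_2\},\quad N_j:=\{r_0<|\zeta_j|<r_3\},\quad I_j:=\{|\zeta_j|<r_1\}.$$
The only nonempty intersections are the annuli $O\cap N_j$ and $N_j\cap I_j$. The set $h'(N_j)$ lies in a ball of radius $\delta$ centred on $\Sigma$. Let $\Gamma_j,A_j,B_j,\xi^j$ be the corresponding data from Step 1.

For a large integer $T$, put $t_j:=(r/\zeta_j)^T$ on $N_j$. There is $\kappa<1$ such that $|t_j|\leq\kappa^T$ on $O\cap N_j$ and $|t_j^{-1}|\leq\kappa^T$ on $N_j\cap I_j$.

\textbf{Step 3: Gluing.}
Consider the Banach space of tuples $(\alpha_j,\beta_j)_j$, where $\alpha_j$ and $\beta_j$ are bounded holomorphic $\bC^s$-valued maps on $\Omega\times(O\cap N_j)$ and $\Omega\times(N_j\cap I_j)$ respectively. Cauchy integrals give decompositions
$$\alpha_j=\alpha_j^{\mathrm{out}}-\alpha_j^{\mathrm{in}},\qquad\beta_j=c_j-b_j.$$
In the variable $w$, the maps $\alpha_j^{\mathrm{out}}$, $\alpha_j^{\mathrm{in}}$, $c_j$ and $b_j$ are holomorphic on $\bP^1\setminus\{|\zeta_j|\leq r_2\}$, $\{|\zeta_j|<r_3\}$, $I_j$ and $N_j$ respectively. These linear operators are bounded for the supremum norms. Indeed, near either boundary curve of an annulus, one summand is bounded by the Cauchy estimate and the other by the displayed identity. Put
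$$a:=\sum_j\alpha_j^{\mathrm{out}}\ \text{ on }\Omega\times O,\qquad a_j:=\alpha_j^{\mathrm{in}}+\sum_{i\neq j}\alpha_i^{\mathrm{out}}\ \text{ on }\Omega\times N_j.$$
Then $a=a_j+\alpha_j$ over $O\cap N_j$, and $c_j=b_j+\beta_j$ over $N_j\cap I_j$.

We solve the equations
\begin{equation}\label{Fixed}
\alpha_j=t_jA_j(p,h',a_j,b_j,t_j),\qquad\beta_j=t_j^{-1}B_j(p,h',a_j,b_j,t_j^{-1}).
\end{equation}
On a small ball in the Banach space, independent of $T$, the right-hand sides have norm and Lipschitz constant $O(\kappa^T)$. So for large $T$ there is a unique solution in this ball, and it has norm $O(\kappa^T)$. By (\ref{Ends}) and (\ref{Fixed}), the formulas
$$G(p,w):=
\begin{cases}
\Psi(p,h'(w),a(p,w)) & (w\in O),\\
\Gamma_j(p,h'(w),a_j(p,w),b_j(p,w);t_j(w)) & (w\in N_j),\\
\Psi(p,\xi^j,c_j(p,w)) & (w\in I_j)
\end{cases}$$
agree on the overlaps. They define a holomorphic map $G:\Omega\times\bP^1\to Y$.

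\textbf{Step 4: Conclusion.}
Taking first $\eta$ small and then $T$ large, we make $G$ as close as we wish on $\Omega\times L'$ to
$$G_0(z,u,w):=\chi(z,h(w),u_0+wu_1).$$
Fix distinct points $w_1,w_2\in L'$. For $(z,u)$ in a fixed compact neighbourhood of $K\times\{0\}$ in $\Omega$, the map $u\mapsto(G_0(z,u,w_1),G_0(z,u,w_2))$ has invertible differential. By the Cauchy estimates, the same holds for $G$. Hence the curves $G(z,u,\cdot)$ are very free on this neighbourhood, by (\ref{TwoPoint}). In particular, $G(z,0,w)$ is a very free family which approximates $\varphi$.

Next, $G_0(z,0,w)=\varphi(z,w)$ and $\partial G_0/\partial u_0$ is invertible. When $G$ is close enough to $G_0$, the equation
$$G(z,(u_0,0),w)=\varphi(z,w)$$
therefore has a unique small solution $u_0(z,w)$, which is holomorphic near $K\times L$. Then
$$((z,w),t)\mapsto G\bigl(z,(u_0(z,w),0),w+t\bigr)$$
is a very free family over $K\times L$ whose value at $t=0$ is $\varphi$. Thus $\varphi$ is liftable.

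\textbf{Step 5: The real case.}
Take $L'$, the added coordinate of $h$, $\chi$ and $\Omega$ real. Choose the graph invariant under conjugation and such that $E$ contains $\bP^1(\bR)$. Then the domains $D_j$ occur in pairs of distinct conjugate domains. Replace $h'(w)$ by its average with $\overline{h'(\overline w)}$.

Choose $\zeta_j$, $\Gamma_j$ and the Cauchy decompositions for the domains in the upper half-plane, and use their conjugates for the others. The equations (\ref{Fixed}) are then invariant under conjugation. By uniqueness their solution is invariant, so $G$ is real.
\end{proof}

\subsection{Two consequences}

\begin{proof}[Proof of Theorem \ref{MainThm2}]
We use induction on $m$. Every holomorphic map $K\to Y$ is liftable. This is the hypothesis if $m=0$, and follows from the theorem for $m-1$ if $m>0$.

Choose a compact convex neighbourhood $M$ of $L$ such that $\varphi$ is holomorphic on $K\times M$. Choose a continuous map $h:\bP^1\to M$ which is the identity near $L$. In the real case, take both of them real. Now apply Proposition \ref{Gluing} with $\Phi=\varphi$.
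\end{proof}

\begin{lem}\label{Purity}
If $Y^\circ\neq\emptyset$, then every irreducible component of $Z:=Y\setminus Y^\circ$ has codimension one.
\end{lem}

\begin{proof}
Suppose that $Z$ has codimension at least two at a point $y\in Z$. Let $M\subset\bC^s$ be a small closed coordinate ball centred at $y$, and let $\Phi:M\to Y$ be the inclusion. Choose a small vector $v$ such that the disc $\{wv:|w|\leq1\}$ meets $Z$ only at its centre.

The complement of $Z$ in the open ball is simply connected. Hence $w\mapsto wv$ extends from the unit disc to a continuous map $h:\bP^1\to M$ with $h(w)\notin Z$ for all $w\neq0$. Apply Proposition \ref{Gluing}, taking $K$ to be a point and $L=\{0\}$. It gives a very free curve through $y$, which is a contradiction.
\end{proof}

\section{Spaces of polynomial solutions}

Let $f=(f_1,\ldots,f_R)$ be a system of forms of degree $d\geq2$ in $N$ variables. For a form $g$, let $\Crit(g)$ be the affine cone $\{\nabla g=0\}$, and let $c(g)$ be its codimension. Put
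$$\sigma(f):=\min\{c(\lambda\cdot f)\mid\lambda\in\bC^R\setminus\{0\}\}.$$
If $f$ defines a smooth complete intersection in $\bP^{N-1}$, then
\begin{equation}\label{Sigma}
\sigma(f)\geq N-R+1.
\end{equation}
Indeed, complete $\lambda\cdot f$ to a basis of the system. By smoothness, the common zero locus of the other $R-1$ forms meets $\Crit(\lambda\cdot f)$ only at the origin.

Let $j\geq0$. Let $P\subset\bR^j$ be either a \emph{rectangle} $\prod_i[0,e_i]$ or a \emph{simplex} $\{e\geq a_1\geq\cdots\geq a_j\geq0\}$, where $e_i$ and $e$ are nonnegative integers. We write $|P|$ for the number of lattice points in $P$. For $x=\sum_{a\in P\cap\bZ^j}x_az^a$ with $x_a\in\bC^N$, write
$$f(x)=\sum_{b\in dP\cap\bZ^j}F_b(x)z^b.$$
Each $F_b$ is an $R$-tuple of forms of degree $d$ in $\nu:=N|P|$ variables. Let $W_P\subset\bC^\nu$ be the scheme defined by these $R|dP|$ forms.

\subsection{Irreducibility}

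For $\lambda=(\lambda_b)_b$ with $\lambda_b\in\bC^R$, write $\lambda\cdot F=\sum_b\lambda_b\cdot F_b$.

\begin{lem}\label{FewSingular}
For every integer $c\geq0$, the closed cone
$$\Lambda_c:=\{\lambda\mid c(\lambda\cdot F)\leq c\}$$
satisfies $\sigma(f)\dim\Lambda_c\leq R(3d)^jc$.
\end{lem}

\begin{proof}
We may assume $\sigma(f)>0$. We first degenerate the equations. Put
$$\omega(a):=\sum_ia_i^2+\sum_{i<l}(a_i-a_l)^2.$$
For $b\in dP\cap\bZ^j$ and $0\leq k<d$, define $a^k=a^k(b)$ by $a^k_i=\lfloor(b_i+k)/d\rfloor$. These points lie in $P$ and have sum $b$. We claim that, up to order, they form the only decomposition of $b$ into $d$ lattice points which minimizes $\sum_k\omega(a^k)$.

Integers with a given sum have the least sum of squares exactly when any two of them differ by at most one. This holds for the numbers $a_i^k$, and also for the numbers $a^k_i-a^k_l$, as $k$ varies. So our decomposition is minimal, and every minimal decomposition has both properties. In such a decomposition, the difference of two members cannot have both a positive and a negative entry. Hence the members are totally ordered coordinatewise. Once they are sorted, each coordinate is determined by $b$. This proves the claim.

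Substitute $\tau^{\omega(a)}x_a$ for $x_a$, and divide $F_b$ by $\tau^{\sum_k\omega(a^k(b))}$. We obtain a family of systems over the $\tau$-line. For $\tau\neq0$ they are equivalent to $F$. For $\tau=0$ we get, up to nonzero constants,
$$F^0_b=\tilde f(x_{a^0(b)},\ldots,x_{a^{d-1}(b)}),$$
where $\tilde f$ is the symmetric multilinear map associated with $f$. The dimension of a cone is upper semicontinuous in families. Applying this first to the critical cones and then to the cones $\Lambda_c$, we see that it is enough to prove the lemma for $F^0$.

Suppose that exactly $\ell>0$ of the vectors $\lambda_b$ are nonzero. It suffices to show
\begin{equation}\label{Sparse}
c(\lambda\cdot F^0)\geq\sigma(f)\,\ell/(3d)^j,
\end{equation}
since the vectors $\lambda$ with a given support of size $\ell$ form a set of dimension $R\ell$. By semicontinuity again, $c(g)$ does not increase when $g$ is replaced by its initial form for some weights on the variables.

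The map $b\mapsto a^0(b)$ is at most $d^j$-to-one. So among the points $a^0(b)$ with $\lambda_b\neq0$, we can choose $k\geq\ell/(3d)^j$ distinct points $v_1,\ldots,v_k$ which are congruent modulo $3$. Put $Q_i=v_i+\{0,1\}^j$, and set $x_a=0$ for all $a\notin\bigcup_iQ_i$.

Any two of the points occurring in one $F^0_b$ have distance at most $1$ in the maximum norm, while different sets $Q_i$ have distance at least $2$. The resulting initial form of $\lambda\cdot F^0$ is therefore a sum $g_1+\cdots+g_k$, where $g_i$ involves only the vectors $x_a$ with $a\in Q_i$. The terms belonging to different $b$ have different multidegrees in the vectors $x_a$. Hence each $g_i$ is nonzero, and
$$c(\lambda\cdot F^0)\geq c(g_1)+\cdots+c(g_k).$$

For general weights on the vectors $x_a$, the initial form of $g_i$ is a single term $\lambda_b\cdot F^0_b$ with $\lambda_b\neq0$. Consider the linear subspace on which all the vectors $x_a$ are equal. The critical cone of this term meets that subspace exactly in $\Crit(\lambda_b\cdot f)$. Intersecting a cone with a linear subspace cannot increase its codimension, so $c(g_i)\geq\sigma(f)$. This proves (\ref{Sparse}).
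\end{proof}

We use the following estimate of Hooley and Katz, stated here for affine cones.

\begin{thm}[\cite{Hoo}]\label{HooleyKatz}
Let $g$ be a nonzero form of degree $d\geq2$ in $\nu$ variables over $\bF_q$, where $q$ is prime to $d$. Then $g$ has $q^{\nu-1}+O_{\nu,d}(q^{\nu-c(g)/2})$ zeros in $\bF_q^\nu$.
\end{thm}

\begin{prop}\label{Irreducible}
Assume $\sigma(f)>2R(3d)^j$. Then any $\rho$ of the equations of $W_P$ define an irreducible subset of $\bC^\nu$ of codimension $\rho$.
\end{prop}

\begin{proof}
Let $H=(H_1,\ldots,H_\rho)$ be the chosen equations and $W$ be their zero locus. By Lemma \ref{FewSingular}, we have $\Lambda_0=\{0\}$ and $\dim\Lambda_c\leq(c-1)/2$ for $c\geq1$.

Spread out over a finitely generated subring of $\bC$, and reduce modulo a general maximal ideal. This preserves these bounds, as well as the number and the dimensions of the geometric irreducible components of $W$. Let $\bF_q$ be a finite extension of the residue field. We count the pairs $(\lambda,x)\in\bF_q^\rho\times\bF_q^\nu$ with $\lambda\cdot H(x)=0$ in two ways. Theorem \ref{HooleyKatz} gives
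$$q^{\rho-1+\nu}+(q^\rho-q^{\rho-1})\,\#W(\bF_q)=q^\nu+(q^\rho-1)q^{\nu-1}+O(q^{\nu-1/2}).$$
Thus $\#W(\bF_q)=q^{\nu-\rho}(1+O(q^{-1/2}))$. By the Lang--Weil estimate, $W$ has dimension $\nu-\rho$ and has only one geometric component of this dimension. It has no smaller component, since it is defined by $\rho$ equations.
\end{proof}

\subsection{Rational curves in the smooth locus}

From now on, $f$ defines the variety $X$ of Theorem \ref{MainThm}. By (\ref{Range}) and (\ref{Sigma}),
$$\sigma(f)>4R(3d)^n.$$
Let $U_P$ be the smooth locus of the projectivization $\bP(W_P)$. For $j=0$ we have $U_P=X$.

\begin{lem}\label{Integral}
If $j\leq n$, then $W_P$ is a reduced and irreducible complete intersection.
\end{lem}

\begin{proof}
By Proposition \ref{Irreducible}, only reducedness has to be proved. Consider the system $f^\sharp(x,y)=(f(x),Df(x)y)$ of $2R$ forms of degree $d$ in $2N$ variables. At a critical point of $\lambda\cdot f(x)+\mu\cdot Df(x)y$, we have $x\in\Crit(\mu\cdot f)$. If $\mu=0$, we have $x\in\Crit(\lambda\cdot f)$. Hence $\sigma(f^\sharp)\geq\sigma(f)$, and Proposition \ref{Irreducible} applies to $f^\sharp$.

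The scheme attached to $f^\sharp$ and $P$ is the total tangent space of $W_P$, which therefore has dimension $2\dim W_P$. So $W_P$ is generically smooth. A generically reduced complete intersection is reduced.
\end{proof}

\begin{lem}\label{RC}
If $P$ is a rectangle and $j\leq n-1$, then $\bP(W_P)$ is rationally connected.
\end{lem}

\begin{proof}
The scheme of $m$-jets of $W_P$ is defined by some of the equations of $W_{P\times[0,m]}$, namely the $F_b$ with $b_{j+1}\leq m$. It is irreducible by Proposition \ref{Irreducible}. By \cite[Theorem 0.1]{Mus}, a local complete intersection variety whose jet schemes are all irreducible has rational singularities. Hence $\bP(W_P)$ is Gorenstein with canonical singularities.

Its anticanonical sheaf is $\cO(N|P|-dR|dP|)$. This is ample, because $|dP|\leq d^j|P|$ and $N>Rd^n$. Finally, a Fano variety with log terminal singularities is rationally connected by \cite{Zha}.
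\end{proof}

Fix a rectangle $P$ with $j\leq n-1$. For $e\geq1$, put $P_e:=P\times[0,e]$. A point of $W_{P_e}$ is a polynomial curve $x(w)$ of degree at most $e$ in $W_P$. We regard it as a section of $\cO_{\bP^1}(e)^\nu$.

\begin{lem}\label{SmoothPoints}
Every point of $U_{P_e}$ defines a morphism $\bP^1\to U_P$ of degree $e$. Conversely, every very free curve of degree $e$ in $U_P$ defines a point of $U_{P_e}$.
\end{lem}

\begin{proof}
Let $\rho=R|dP|$. For $x\in W_{P_e}$, the Jacobian matrix of the equations of $W_P$ gives a map of sheaves
$$J:\cO_{\bP^1}(e)^\nu\to\cO_{\bP^1}(de)^\rho.$$
Since $W_{P_e}$ is a complete intersection, it is smooth at $x$ if and only if $J$ is surjective on global sections. In that case $J$ is surjective at each point of $\bP^1$. So all the values of $x$ are smooth points of $W_P$, and they are nonzero because $d\geq2$.

Conversely, let $x$ represent a very free curve $\gamma$ of degree $e$ in $U_P$. Then $J$ is surjective, and its kernel $\cK$ fits into the Euler sequence
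$$0\to\cO_{\bP^1}\to\cK\to\gamma^*T_{U_P}\to0.$$
Hence $H^1(\bP^1,\cK)=0$, and $J$ is surjective on global sections.
\end{proof}

\begin{prop}\label{Strong}
If $P$ is a rectangle and $j\leq n-1$, then every point of $U_P$ lies on a very free curve $\bP^1\to U_P$.
\end{prop}

\begin{proof}
Take a resolution $Y\to\bP(W_P)$ which is an isomorphism over $U_P$. By Lemma \ref{RC}, $Y$ is a smooth projective rationally connected variety. So any two points of $Y$ lie on a rational curve, and two general points lie on one of bounded degree \cite[IV.3]{Kol}. Multiplying a parametrization by a linear polynomial, we can rescale its values at $0$ and $1$ independently. Thus, for all large $e$, the map
$$W_{P_e}\to W_P\times W_P,\qquad x\mapsto(x(0),x(1))$$
is dominant. By Lemmas \ref{Integral} and \ref{SmoothPoints}, a general point of $W_{P_e}$ defines a curve in $U_P$. By generic smoothness and (\ref{TwoPoint}), this curve is very free. Since $W_{P_e}$ is irreducible, the points defining very free curves in $U_P$ are dense in it for the Euclidean topology.

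In particular $U_P^\circ\neq\emptyset$. Suppose that $Z=U_P\setminus U_P^\circ$ contains a point $y$. By Lemma \ref{Purity}, $Z$ is defined near $y$ by one holomorphic equation $g=0$. Join $y$ to a point of $U_P^\circ$ by a rational curve in $Y$. For large $e$, this gives a point $x\in W_{P_e}$ such that $[x(0)]=y$ and $g([x(w)])$ has an isolated zero at $w=0$.

Approximate $x$ by points $x'$ which define very free curves in $U_P$. By Hurwitz's theorem, $g([x'(w)])$ has a zero near $w=0$. So a very free curve meets $Z$, which contradicts the definition of $Z$.
\end{proof}

\section{Approximation in several variables}

\subsection{Proof of the main theorem}

\begin{prop}\label{Induction}
Let $P\subset\bR^j$ be a rectangle and $K\subset\bC^m$ be a box, where $j+m\leq n$. Every holomorphic map $\varphi:K\to U_P$ is a uniform limit of morphisms $(\bP^1)^m\to U_P$. If $f$, $K$ and $\varphi$ are real, then the morphisms can be taken to be defined over $\bR$.
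\end{prop}

\begin{proof}
We use induction on $m$; the case $m=0$ is trivial. Let $m\geq1$, and write $K=K'\times L$ with $L\subset\bC$. Since $j\leq n-1$, Proposition \ref{Strong} allows us to apply Theorem \ref{MainThm2} to $U_P$. So $\varphi$ is approximated by a very free family
$$G:K'\times\bP^1\to U_P.$$
Its curves have a common degree $e\geq1$. By Lemma \ref{SmoothPoints}, $G$ corresponds to a holomorphic map $K'\to U_{P_e}$. By induction, this map is a uniform limit of morphisms $\psi:(\bP^1)^{m-1}\to U_{P_e}$.

By Lemma \ref{SmoothPoints} again, evaluation is a morphism $U_{P_e}\times\bP^1\to U_P$. Composing it with $\psi\times\mathrm{id}$, we get morphisms $(\bP^1)^m\to U_P$ which converge to $G$ on $K'\times\bP^1$. In the real case, every map in this argument can be taken real.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Proposition \ref{Induction}, with $j=0$ and $m=n$, approximates $\varphi$ by morphisms $(\bP^1)^n\to X$. This proves (2).

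For (1), we may now assume that $\varphi(z)=[x(z)]$, where $x\in\bC[z_1,\ldots,z_n]^N$ has no zero on $K$ and satisfies $f(x)=0$. Let $e\geq1$ bound the total degree of $x$. Let $W$ be the space of all polynomial solutions of $f=0$ of total degree at most $e$. The change of exponents
$$a\mapsto(a_1+\cdots+a_n,\ a_2+\cdots+a_n,\ \ldots,\ a_n)$$
identifies $W$ with $W_P$ for a simplex $P\subset\bR^n$. Hence $W$ is irreducible by Lemma \ref{Integral}. The solutions whose homogenizations in degree $e$ have no base point on $\bP^n$ form a Zariski open subset of $W$. If this subset is nonempty, it is dense for the Euclidean topology, and (1) follows.

It remains to find one morphism $\bP^n\to X$ of degree $e$. Suppose that $f$ vanishes on a vector subspace $A\subset\bC^N$ of dimension $k\leq n$. The condition that $f$ vanish on $A+\bC v$ consists of $R\binom{d-1+k}{k}\leq Rd^n$ homogeneous equations of positive degree in $v$. Since $N-n>Rd^n$, these have a nonzero solution in any complement of $A$. By induction, $X$ contains a linear subspace $\bP^n$. Compose its inclusion with the map which raises each coordinate to the $e$-th power.
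\end{proof}

\subsection{Other source spaces}

\begin{proof}[Proof of Corollary \ref{MainCor}]
(1) The variety $X$ is Fano, hence rationally connected. By Theorem \ref{Oka}, it is an Oka manifold. We use the Oka principle \cite[Theorem 5.4.4]{For2}: a continuous map from a Stein manifold to $X$ is homotopic to a holomorphic one. Moreover, one may require approximation on a holomorphically convex compact set near which the map is holomorphic, or interpolation on a closed submanifold on which it is holomorphic.

After shrinking the neighbourhood of $K$, the given map extends to a null-homotopic continuous map on $V$. So it is approximated on $K$ by a null-homotopic holomorphic map $V\to X$. This map extends continuously to $\bC^n$, and therefore also holomorphically. Apply Theorem \ref{MainThm}(1) on a polydisc containing $K$.

(2) Since the map is null-homotopic, it extends to a $C^\infty$ map $\bR^n\to X(\bR)$. Let $Q\subset\bR^n$ be a closed cube containing $V$. Embed $X(\bR)$ real analytically in a Euclidean space. Approximate the extension near $Q$ by a polynomial map, and compose with a real analytic tubular retraction onto $X(\bR)$. Thus we may assume that the map is real analytic near $Q$.

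Its complexification is a real holomorphic map on a real box which contains $Q$ in its interior. Apply Theorem \ref{MainThm}(2) on this box. By the Cauchy estimates, the approximating morphisms converge on $V$ together with all their derivatives. Their restrictions to $V$ are regular maps to $X(\bR)$.
\end{proof}

\begin{thebibliography}{ADGWX}

\bibitem[AF]{AF} A. Alarc\'on and F. Forstneri\v{c}, \emph{Oka-1 manifolds}, arXiv:2303.15855.

\bibitem[ADGWX]{ADGWX} S. An, Y.-H. Du, B. Guo, P.-C. Wang and S.-Y. Xie, \emph{Local characterizations of Oka manifolds}, arXiv:2610.10475.

\bibitem[BK]{BK} J. Bochnak and W. Kucharz, \emph{On approximation of maps into real algebraic homogeneous spaces}, J. Math. Pures Appl. \textbf{161} (2022).

\bibitem[BR]{BR} R. Beheshti and E. Riedl, \emph{Linear subspaces of hypersurfaces}, Duke Math. J. \textbf{170} (2021).

\bibitem[BV]{BV} T. Browning and P. Vishe, \emph{Rational curves on smooth hypersurfaces of low degree}, Algebra Number Theory \textbf{11} (2017).

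\bibitem[BW]{BW} O. Benoist and O. Wittenberg, \emph{The tight approximation property}, J. reine angew. Math. \textbf{776} (2021).

\bibitem[BY]{BY} T. Browning and S. Yamagishi, \emph{Rational surfaces on low degree hypersurfaces}, preprint.

\bibitem[DGX]{DGX} Y.-H. Du, B. Guo and S.-Y. Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.

\bibitem[dJS]{dJS} A. J. de Jong and J. Starr, \emph{Low degree complete intersections are rationally simply connected}, preprint, 2006.

\bibitem[For1]{For1} F. Forstneri\v{c}, \emph{Holomorphic flexibility properties of complex manifolds}, Amer. J. Math. \textbf{128} (2006).

\bibitem[For2]{For2} F. Forstneri\v{c}, \emph{Stein Manifolds and Holomorphic Mappings}, 2nd ed., Springer, 2017.

\bibitem[GH]{GH} J. Glas and M. Hase-Liu, \emph{Terminal singularities of the moduli space of curves on low degree hypersurfaces and the circle method}, preprint, 2024.

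\bibitem[Gou]{Gou} A. Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[Gro]{Gro} M. Gromov, \emph{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem[Has]{Has} M. Hase-Liu, \emph{Birch's theorem over function fields with quadratically many variables}, arXiv:2608.27285.

\bibitem[Hoo]{Hoo} C. Hooley, \emph{On the number of points on a complete intersection over a finite field}, with an appendix by N. M. Katz, J. Number Theory \textbf{38} (1991).

\bibitem[KM]{KM} Y. Kusakabe and T. Miyazaki, \emph{Meromorphic approximation of holomorphic maps into algebraically elliptic projective varieties}, arXiv:2610.32384.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem[KZ]{KZ} S. Kaliman and M. Zaidenberg, \emph{Algebraic Gromov's ellipticity of cubic hypersurfaces}, preprint, 2024.

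\bibitem[LP]{LP} T. Lam and A. Postnikov, \emph{Alcoved polytopes, I}, Discrete Comput. Geom. \textbf{38} (2007).

\bibitem[Mus]{Mus} M. Musta\c{t}\u{a}, \emph{Jet schemes of locally complete intersection canonical singularities}, Invent. Math. \textbf{145} (2001).

\bibitem[RM]{RM} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. \textbf{213} (2018).

\bibitem[Siu]{Siu} Y.-T. Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. \textbf{38} (1976).

\bibitem[Stu]{Stu} B. Sturmfels, \emph{Gr\"obner Bases and Convex Polytopes}, Amer. Math. Soc., 1996.

\bibitem[Wu]{Wu} P. Wu, \emph{Approximation of sections over real curves}, arXiv:2611.41331.

\bibitem[Zha]{Zha} Q. Zhang, \emph{Rational connectedness of log $\mathbb{Q}$-Fano varieties}, J. reine angew. Math. \textbf{590} (2006).

\end{thebibliography}

\end{document}
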